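# Sharp dimension bounds for singular sets of nonlinear elliptic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For uniformly elliptic systems $\operatorname{div}a(x,Du)=0$ with $\alpha$-Hölder coefficients, we prove that the interior singular set has Hausdorff dimension at most $n(n-2)/(n-2+2\alpha)$, and that this bound is optimal. We also show that the classical bound $n-2$ for minimizers of smooth uniformly convex integrals is optimal. For general systems $\operatorname{div}a(x,u,Du)=0$, we prove that almost every boundary point is regular, for every $\alpha>0$.

## 1. Introduction

Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be bounded and open, and let $u\in W^{1,2}(\Omega,\mathbb R^N)$ be a weak solution of
$$\operatorname{div}a(x,u,Du)=0.\tag{1}$$
We assume that $a$ and $D_\xi a$ are continuous on $\overline\Omega\times\mathbb R^N\times\mathbb R^{N\times n}$, and that
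$$
\begin{gathered}
|a(x,u,\xi)|\le L(1+|\xi|),\qquad |D_\xi a|\le L,\qquad D_\xi a\,\eta\cdot\eta\ge\nu|\eta|^2,\\
|a(x,u,\xi)-a(y,v,\xi)|\le L\,\omega(|x-y|+|u-v|)\,(1+|\xi|).
\end{gathered}\tag{H}
$$
Here $\nu>0$ and $\omega$ is a *modulus*: a concave nondecreasing function with values in $[0,1]$ and $\omega(0+)=0$. We write $(\mathrm H_\alpha)$ when $\omega(t)=\min\{1,t^\alpha\}$, $0<\alpha<1$.

A point of $\overline\Omega$ is *regular* if $Du$ is continuous in a relative neighbourhood of it. The other points form $\operatorname{Sing}u$. An integrand $F\in C^{1,1}(\mathbb R^{N\times n})$ is *elliptic* if $cI\le D^2F\le CI$ a.e., for some $c,C>0$. We write $\dim$ for Hausdorff dimension.

### Previous results

*Autonomous integrals.* If $F$ is smooth and elliptic, the interior singular set of a minimizer of $\int F(Du)$ has dimension less than $n-2$; see [Gi]. Singular minimizers were constructed by Nečas [N], Šverák–Yan [SY] and Mooney–Savin [MS]. These examples are homogeneous and reach only dimension $n-3$. The gap is recorded in the recent paper of Guerra–Tione [GT], whose own example of codimension two is polyconvex but not convex.

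*Hölder coefficients.* For $a=a(x,\xi)$, Mingione [M1] proved the bound $n-2\alpha$. With dependence on $u$, he obtained the same bound for $n\le4$ and a weaker one in general [M2]. In the recent estimate of De Filippis–Kristensen–Mingione–Strong for quasiconvex integrals [DKMS], the codimension also tends to zero with $\alpha$. Whether such dependence on $\alpha$ is real is listed as open in [B, §6.3].

*Continuous coefficients.* Foss–Mingione [FM] proved that $u$ is Hölder continuous outside a closed Lebesgue null set. Isernia–Leone–Verde [ILV] proved this for Orlicz growth and VMO coefficients.

*The boundary.* Duzaar–Kristensen–Mingione [DKM] proved that almost every boundary point is regular if $\alpha>\frac12-\varepsilon$, with $\varepsilon$ a small structural constant, and if either $n\le4$ or $a$ is independent of $u$. See [KM, B] for extensions. For smaller $\alpha$, even the existence of a regular boundary point is listed as open in [B, §6.3].

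### New results

For $0<\alpha\le1$ put
$$d_\alpha=\frac{n(n-2)}{n-2+2\alpha}.$$
Then $d_1=n-2$, and $n-2<d_\alpha<n-2\alpha$ for $\alpha<1$.

**Theorem 1.** Let $0<\alpha<1$.

(a) If $a=a(x,\xi)$ satisfies $(\mathrm H_\alpha)$, then $\dim(\Omega\cap\operatorname{Sing}u)\le d_\alpha$.

(b) For every $d\in(0,d_\alpha)$ there are $N$, a smooth elliptic $F$, a field $f\in C^{0,\alpha}$, and a minimizer $u$ of $\int_{B_1}(F(Du)-f\cdot Du)$ with $\operatorname{Sing}u\subset B_1$ and $\dim\operatorname{Sing}u=d$.

The Euler–Lagrange field $DF(\xi)-f(x)$ in (b) satisfies $(\mathrm H_\alpha)$, so (a) is optimal.

**Theorem 2.** For every $d\in(0,n-2)$ there are $N$, a smooth elliptic $F$, and a minimizer of $\int_{B_1}F(Du)$ whose singular set is a Cantor set in $B_1$ of Hausdorff dimension $d$ and upper Minkowski dimension $n$.

**Theorem 3.** Assume $(\mathrm H_\alpha)$ for some $\alpha\in(0,1)$. Let $\partial\Omega$ be of class $C^{1,\alpha}$, and let $u=g$ on $\partial\Omega$ with $g\in C^{1,\alpha}(\overline\Omega)$. Then $\dim(\partial\Omega\cap\operatorname{Sing}u)<n-1$.

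**Theorem 4.** Assume (H) with any modulus $\omega$. Assume also that, for some modulus $\omega_1$,
$$|D_\xi a(x,u,\xi+\eta)-D_\xi a(x,u,\xi)|\le L\,\omega_1\Big(\frac{|\eta|}{1+|\xi|}\Big).\tag{U}$$
Then there is a relatively closed $\Sigma\subset\Omega$ with $\dim\Sigma\le n-2$ such that $u\in C^{0,\beta}_{\rm loc}(\Omega\setminus\Sigma)$ for all $\beta<1$. Under $(\mathrm H_\alpha)$, also $\Omega\cap\operatorname{Sing}u\subset\Sigma$.

By Theorem 1(b), condition (U) cannot be dropped from the last assertion. We treat only quadratic growth. In our examples $Du$ is unbounded and $N$ depends on $d$.

### Method

The starting point is the mechanism of [ILV, §6], which goes back to [FM]: measure the excess *relative to the size of the gradient*. The error from freezing the coefficients is then small without any gradient bound. Condition (U) is the nondegenerate quadratic analogue of hypothesis $(H_4)$ of [ILV].

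Those papers iterate the relative excess at one point. We sum it over a tree of cubes, where it obeys a linear recursion. This gives all the upper bounds (Sections 2–3).

The examples (Sections 4–6) realize the extremal behaviour of that recursion. They use the null Lagrangian approach of [SY], with a new building block made from Riesz transforms of high order.

### Standard facts

We write $\langle h\rangle_B$ for the mean of $h$ over $B$. Besides basic elliptic theory [Gi], we use the following.

**(R)** Under $(\mathrm H_\alpha)$, a point $x\in\Omega$ is regular if, with $B_r=\Omega\cap B_r(x)$,
$$\liminf_{r\to0}\big\langle|Du-\langle Du\rangle_{B_r}|^2\big\rangle_{B_r}=0,\qquad \limsup_{r\to0}\big(|\langle u\rangle_{B_r}|+|\langle Du\rangle_{B_r}|\big)<\infty .$$
The same holds at a boundary point near which the boundary and the Dirichlet data are $C^{1,\alpha}$ [DG, Gr].

**(D)** If $h\in L^1$ and $0<d<n$, then $r^{-d}\int_{B_r(x)}|h|\to0$ for $\mathcal H^d$-a.e. $x$.

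**(C)** Suppose $\mathcal F_j$ consists of at most $Cb^{dj}$ cubes of side $b^{-j}$, where $b>1$. Then the set of points covered by $\mathcal F_j$ for infinitely many $j$ has dimension at most $d$.

## 2. A recursion on cubes

We treat two settings together.

- In the *interior setting*, $B_r$ is a ball in $\Omega$, and $\mathcal A=\mathbb R^{N\times n}$.
- In the *boundary setting*, $B_r$ is an upper half-ball centred on a flat boundary portion in $\{x_n=0\}$ where $u=0$, and $\mathcal A=\{\zeta\otimes e_n:\zeta\in\mathbb R^N\}$.

Define
$$e(B)^2=\min_{A\in\mathcal A}\langle|Du-A|^2\rangle_B,\qquad m(B)^2=1+\langle|Du|^2\rangle_B .$$
Then $e\le m$. For $B'\subset B$ we have
$$|m(B')-m(B)|\le2\,(|B|/|B'|)^{1/2}e(B),\tag{2}$$
by comparing both terms with $(1+|A|^2)^{1/2}$, where $A$ is optimal for $B$.

**Lemma 5.** There is $\kappa\in(0,1)$, depending only on $n,N,\nu,L$, with the following property. Given $B_r$ with centre $x_0$, put
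$$e=e(B_r),\qquad m=m(B_r),\qquad \delta=\delta(B_r)=\omega(rm)^\kappa .$$
Let $a_0=a(x_0,\langle u\rangle_{B_r},\cdot)$, and let $v\in u+W_0^{1,2}(B_{r/2})$ solve $\operatorname{div}a_0(Dv)=0$. Then
$$\langle|Du-Dv|^2\rangle_{B_{r/2}}\le C\delta m^2,\qquad r^2\langle|D^2v|^2\rangle_{B_{r/4}}\le C(e^2+\delta m^2).$$
If $a$ is independent of $u$, the same holds with $\delta=\omega(r)^2$.

*Proof.* Testing both systems with $u-v$ gives
$$\langle|Du-Dv|^2\rangle_{B_{r/2}}\le C\big\langle\omega(r+|u-\langle u\rangle_{B_r}|)^2(1+|Du|)^2\big\rangle_{B_{r/2}}.$$
If $a$ is independent of $u$, the argument of $\omega$ is just $r$. In general, Gehring's lemma gives $q>2$ with $\langle(1+|Du|)^q\rangle_{B_{r/2}}\le Cm^q$, in both settings. By Hölder's inequality, $\omega\le1$, and the inequalities of Jensen and Poincaré, the right side is at most $C\omega(rm)^{1-2/q}m^2$. Take $\kappa=1-2/q$.

Difference quotients give, for $A\in\mathcal A$,
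$$r^2\langle|D\partial_iv|^2\rangle_{B_{r/4}}\le C\langle|Dv-A|^2\rangle_{B_{r/2}}.$$
This holds for all $i$ in the interior and for $i<n$ at the boundary. In the latter case the system gives
$$\partial_n[a_0(Dv)e_n]=-\sum_{i<n}\partial_i[a_0(Dv)e_i].$$
By strong monotonicity, $\partial_nv$ is a Lipschitz function of $a_0(Dv)e_n$ and $\partial_1v,\dots,\partial_{n-1}v$. So the estimate holds for $i=n$ too. Choose $A$ optimal for $B_r$. ∎

Let $b\ge8$ be an integer. We use half-open $b$-adic cubes of $\mathbb R^n$ in the interior setting, and of $\mathbb R^{n-1}\times\{0\}$ in the boundary setting. Cubes of generation $j$ have side $b^{-j}$, and $Q_j(x)$ is the one containing $x$.

To a cube $Q$ of side $\ell$ attach the concentric ball or half-ball $B_Q$ of radius $4\sqrt n\,\ell$. Write $e(Q),m(Q),\delta(Q)$ for the corresponding quantities. We consider only cubes for which $B_Q$ lies in the domain.

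Write $Q'\prec Q$ if $Q'$ is a child of $Q$. The sets $B_{Q'}$ lie in $\frac14B_Q$, and their overlap is bounded in terms of $n$. With $v$ from Lemma 5 for $B_Q$, Poincaré's inequality gives
$$e(Q')^2\le C\big\langle|Du-Dv|^2+(\ell/b)^2|D^2v|^2\big\rangle_{B_{Q'}}.$$
At the boundary, this uses that the tangential derivatives of $v$ have zero trace. Summing,
$$\sum_{Q'\prec Q}e(Q')^2\le C_0b^{n-2}e(Q)^2+C_0b^n\delta(Q)m(Q)^2,$$
with $C_0$ independent of $b$. Given any $s>n-2$, we can therefore fix $b$ so that
$$\sum_{Q'\prec Q}e(Q')^2\le\tfrac12b^se(Q)^2+C_b\,\delta(Q)m(Q)^2.\tag{3}$$

Fix a root cube $Q_*$. Constants may now depend on $b$ and $Q_*$. For $Q\subset Q_*$ define the relative excess
$$X(Q)=\frac{e(Q)^2}{M(Q)^2}\le1,\qquad M(Q)=\max_{Q\subset R\subset Q_*}m(R),$$
where $R$ ranges over $b$-adic cubes. Since $M(Q')\ge M(Q)\ge m(Q)$, inequality (3) gives
$$\sum_{Q'\prec Q}X(Q')\le b^sX(Q)+C_b\,\delta(Q).\tag{4}$$

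**Lemma 6.** Assume $(\mathrm H_\alpha)$. If $x\in Q_*$ and $X(Q_j(x))\le b^{-\varepsilon j}$ for some $\varepsilon>0$ and all large $j$, then $x$ is regular.

*Proof.* Write $Q_j=Q_j(x)$. By (2),
$$M(Q_{j+1})\le\big(1+2b^{n/2}X(Q_j)^{1/2}\big)M(Q_j).$$
So $M(Q_j)$ is bounded, and $e(Q_j)\to0$. For $b^{-j-1}<r\le b^{-j}$, the set $B_r(x)$ lies in $B_{Q_j}$ and has comparable measure. Hence $m(B_r(x))$ is bounded and $e(B_r(x))\to0$. The means of $u$ converge by Poincaré's inequality. Apply (R). ∎

## 3. The upper bounds

### Proof of Theorem 1(a)

Choose $n-2<s<n-2\alpha$. For a cube of generation $j$, the last term of (4) is at most $C_1b^{-2\alpha j}$. Let $S_j$ be the sum of $X$ over the cubes of generation $j$ in $Q_*$. Then $S_{j+1}\le b^sS_j+Cb^{(n-2\alpha)j}$, so
$$S_j\le Cb^{(n-2\alpha)j}.\tag{5}$$

We now subtract the errors created after a given generation $i$. Define
$$Z_i=b^{-2\alpha i},\qquad Z_{j+1}=b^sZ_j+C_1b^{-2\alpha j}\quad(j\ge i).$$
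With $C$ independent of $i$ and $j$,
$$b^{s(j-i)-2\alpha i}\le Z_j\le Cb^{s(j-i)-2\alpha i}.\tag{6}$$
For $Q$ of generation $j\ge i$, inequality (4) and $X\ge0$ give
$$\sum_{Q'\prec Q}(X(Q')-Z_{j+1})_+\le\Big(\sum_{Q'\prec Q}X(Q')-Z_{j+1}\Big)_+\le b^s(X(Q)-Z_j)_+ .$$
Thus the sum of $(X-Z_j)_+$ over generation $j$ is at most $b^{s(j-i)}S_i$. By (5) and (6),
$$\#\{Q\subset Q_*\text{ of generation }j:\ X(Q)>2Z_j\}\le Cb^{ni}.$$

Fix $\tau$ with $s/(s+2\alpha)<\tau<1$. For each large $j$, apply this with $i=\lceil\tau j\rceil$. Since $s(1-\tau)<2\alpha\tau$, (6) gives $2Z_j\le b^{-\varepsilon j}$ for some $\varepsilon>0$ and all large $j$. So at most $Cb^{n\tau j}$ cubes of generation $j$ have $X>b^{-\varepsilon j}$.

By Lemma 6 and (C), $\dim(Q_*\cap\operatorname{Sing}u)\le n\tau$. Countably many root cubes cover $\Omega$. Let $\tau\downarrow s/(s+2\alpha)$, and then $s\downarrow n-2$. ∎

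### Proof of Theorem 3

Subtract $g$ and flatten the boundary with finitely many $C^{1,\alpha}$ charts $\Phi$. The map $(u-g)\circ\Phi$ solves (1) with the field
$$|\det D\Phi|\;a\big(\Phi,\ v+g\circ\Phi,\ \xi(D\Phi)^{-1}+Dg\circ\Phi\big)(D\Phi)^{-T},$$
which satisfies $(\mathrm H_\alpha)$ with new constants. So we may work in the boundary setting.

Take $s=n-\frac32$ and $\beta=\alpha\kappa/4$, so that $s<n-1-\beta$. Call a cube of side $\ell$ *good* if $m(Q)\le\ell^{-3/4}$. A good cube has $\delta(Q)\le C\ell^\beta$.

Apply (D) to $1+|Du|^2$. Outside a set of dimension at most $n-\frac32$, each boundary point $x$ has $Q_j(x)$ good for all large $j$. It therefore suffices to fix $Q_*$ and consider those $x\in Q_*$ for which every $Q_j(x)\subset Q_*$ is good.

Let $S_j$ be the sum of $X(Q)$ over the cubes $Q$ of generation $j$ such that all cubes from $Q$ up to $Q_*$ are good. There are at most $Cb^{(n-1)j}$ of them. So (4) gives
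$$S_{j+1}\le b^sS_j+Cb^{(n-1-\beta)j},\qquad\text{hence}\qquad S_j\le Cb^{(n-1-\beta)j}.$$
At most $Cb^{(n-1-\beta+\varepsilon)j}$ of these cubes have $X>b^{-\varepsilon j}$. Apply Lemma 6 and (C), and let $\varepsilon\downarrow0$. The boundary singular set in this chart has dimension at most $n-1-\beta$. ∎

### Proof of Theorem 4

*Step 1: a relative regularity criterion.* This is a version of the criterion in [FM, ILV]. Use the notation of Lemma 5, and put
$$Y=e^2/m^2,\qquad E^2=e^2+\delta m^2,\qquad A=\langle Du\rangle_{B_r}.$$
Suppose $Y,\delta<\varepsilon\le\frac14$. Then $1+|A|\ge m/2$. By Lemma 5 and Sobolev's inequality,
$$\big\langle|Dv-A|^{2n/(n-2)}\big\rangle_{B_{r/4}}\le CE^{2n/(n-2)}.$$

Let $h\in v+W^{1,2}_0(B_{r/4})$ solve $\operatorname{div}(Da_0(A)Dh)=0$. Test with $v-h$, and use (U) and the inequalities of Hölder and Jensen:
$$\langle|Dv-Dh|^2\rangle_{B_{r/4}}\le C\Big\langle\omega_1\Big(\frac{2|Dv-A|}{m}\Big)^2|Dv-A|^2\Big\rangle_{B_{r/4}}\le C\omega_1(E/m)^{2/n}E^2.$$
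Linear theory gives $r|D^2h|\le CE$ on $B_{r/8}$. So for $\theta\le\frac18$,
$$e(B_{\theta r})^2\le C\big(\theta^2+\theta^{-n}\omega_1(\sqrt{2\varepsilon})^{2/n}\big)E^2+C\theta^{-n}\delta m^2 .$$
Fix $\theta$ small and then $\varepsilon$ small. Together with (2), this yields
$$\tfrac12\le\frac{m(B_{\theta r})}{m(B_r)}\le2,\qquad Y(B_{\theta r})\le\tfrac12Y(B_r)+C_2\delta(B_r),\tag{7}$$
with $C_2\ge1$.

Choose $\varrho>0$ with $C_2\omega(\varrho)^\kappa<\varepsilon/2$. By (7), the conditions
$$Y(B_r(x))<\varepsilon,\qquad r\,m(B_r(x))<\varrho\tag{8}$$
pass from $r$ to $\theta r$, and $rm$ drops by a factor of at least $4$. These conditions are open in $x$.

Suppose (8) holds on a ball $B_r(x)\Subset\Omega$. Along the radii $\theta^jr$ we get $\delta\to0$, and hence $Y\to0$, uniformly for centres near $x$. By (2), the ratios of successive values of $m$ tend to $1$ uniformly. So $m(B_\rho)\le C_\beta\rho^{\beta-1}$ for every $\beta<1$, and Morrey's lemma gives $u\in C^{0,\beta}$ near $x$.

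Under $(\mathrm H_\alpha)$, both $\delta$ and $Y$ decay geometrically. Then $m$ is bounded by (2), and Campanato's theorem shows that $Du$ is Hölder continuous near $x$.

*Step 2: counting.* Let $\Sigma$ be the relatively closed set of $x$ for which (8) fails on every $B_r(x)\Subset\Omega$. By (D), we may discard the points where $r\,m(B_r(x))\not\to0$.

At any remaining $x\in\Sigma$, we have $\delta(Q_j(x))\to0$, and $Y(B_r(x))\ge\varepsilon$ for all small $r$. For $Q=Q_j(x)$ and $r=b^{-j}$ with $j$ large, (2) gives
$$m(Q)\le m(B_r(x))+Ce(Q)\le\varepsilon^{-1/2}e(B_r(x))+Ce(Q)\le C_3e(Q).$$

Fix $s>n-2$. Call $Q$ *bad* if $m(Q)\le C_3e(Q)$ and $C_bC_3^2\delta(Q)\le\frac12b^s$. All small cubes containing such an $x$ are bad. On a bad cube the error in (3) is absorbed:
$$\sum_{Q'\prec Q}e(Q')^2\le b^se(Q)^2,\qquad\text{while}\qquad e(Q)\ge1/C_3.$$
Hence at most $Cb^{sj}$ cubes of generation $j$ are joined to a given root by a chain of bad cubes. By (C), $\dim\Sigma\le s$. Let $s\downarrow n-2$. ∎

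## 4. Integrands from null Lagrangians

If $P$ is a linear combination of $2\times2$ minors, then $\operatorname{div}DP(Du)=0$ for every $u\in W^{1,2}_{\rm loc}$. Following [SY], we look for $F$ with $DF=DP$ on the range of $Du$.

Call a set $K\subset\mathbb R^{N\times n}$ *$P$-positive* if, for some $c>0$,
$$P(A-A')\ge c|A-A'|^2\qquad\text{for all }A,A'\in K.$$

We first record a smoothing operation. Let $H$ be elliptic, let $\{\zeta_i\}$ be a locally finite smooth partition of unity with compact supports, and let $\varphi_\epsilon$ be a mollifier. Put
$$H^\sharp=\sum_i\zeta_i\,(H*\varphi_{\epsilon_i})=H+\sum_ig_i,\qquad g_i=\zeta_i\,(H*\varphi_{\epsilon_i}-H).\tag{9}$$
The Hessian of $H^\sharp$ is $\sum\zeta_i\,(D^2H*\varphi_{\epsilon_i})$ plus terms containing at most one derivative of $H*\varphi_{\epsilon_i}-H$. So $H^\sharp$ is smooth and elliptic whenever each $\epsilon_i$ is small enough.

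**Lemma 7.** If $K$ is $P$-positive, there is an elliptic $F$ with $F=P$ and $DF=DP$ on $K$. If $K$ is also a smooth embedded submanifold and a closed set, then $F$ can be chosen smooth.

*Proof.* We use the following theorem of Azagra–Mudarra [AM]. Suppose a $1$-jet $(q,Dq)$ on an arbitrary set satisfies
$$q(A)-q(A')-Dq(A')\cdot(A-A')\ge\frac1{2M}|Dq(A)-Dq(A')|^2.$$
Then it extends to a convex function with $M$-Lipschitz gradient.

For $q=P-\frac c2|\cdot|^2$ on $K$, the left side equals $q(A-A')\ge\frac c2|A-A'|^2$. So the theorem applies with $M$ large. Adding back $\frac c2|\cdot|^2$ gives an elliptic extension $F_0$.

Now let $K$ be a submanifold as stated. Put $d=\operatorname{dist}(\cdot,K)$ and $F_1=P+\Lambda d^2$, which is smooth near $K$. At a point of $K$, its Hessian form on a vector $Z$ is $2P(Z)+2\Lambda|Z^\perp|^2$, where $Z^\perp$ is the normal part. On tangent vectors, $P(Z)\ge c|Z|^2$. So for large $\Lambda$ we have $c'I\le D^2F_1\le C'I$ on some proper open set $U\supset K$.

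Put $d'=\operatorname{dist}(\cdot,U^c)$. Where $d<d'$, the segment to a nearest point of $K$ lies in $U$. At such points,
$$|F_1-F_0|\le Cd^2,\qquad|DF_1-DF_0|\le Cd.$$

Let $\tilde d,\tilde d'$ be the regularized distances [S, Ch. VI]. Thus $\tilde d$ is smooth off $K$, comparable to $d$, and satisfies $|D^j\tilde d|\le C_jd^{1-j}$; the same holds for $\tilde d'$ and $U^c$. Take a smooth $\vartheta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Set
$$\eta=\vartheta\big(\epsilon\log(\tilde d/\tilde d')\big).$$
This extends smoothly by $1$ near $K$ and by $0$ near $U^c$. For small $\epsilon$ it is supported in $\{d<d'\}$, and $|D^j\eta|\le C\epsilon d^{-j}$ for $j=1,2$. Hence $H=\eta F_1+(1-\eta)F_0$ satisfies
$$D^2H=\eta D^2F_1+(1-\eta)D^2F_0+O(\epsilon),$$
and $H$ is elliptic for small $\epsilon$.

Finally, apply (9) with a partition so fine that every support meeting $K$ lies in the interior of $\{\eta=1\}$. Omit the mollification for those indices. The resulting function is smooth and elliptic, and equals $F_1$ near $K$. ∎

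### The null Lagrangian

For an $n\times n$ matrix $Z$, let $\pi(Z)=(\operatorname{tr}Z)^2-\operatorname{tr}(Z^2)$. This is twice the sum of its principal $2\times2$ minors.

Given $k\ge1$, take $\mathbb R^N=\mathbb R^{1+n}\otimes(\mathbb R^n)^{\otimes(2k-1)}$. Then $\mathbb R^{N\times n}$ is the space of $\mathbb R^{1+n}$-valued tensors of order $2k$, with the last index as column index. Norms of tensors are Euclidean. Let $\operatorname{tr}$ contract the first two tensor indices, so that $\operatorname{tr}^kA\in\mathbb R^{1+n}$.

For $0\le i<k$, regard $\operatorname{tr}^iA$ as a list of $n\times n$ matrices in its last two indices. Let $P(A)$ be the sum of $\pi$ over all these matrices and all these $i$. Each matrix has the form $RA$ with $R$ a constant $n\times N$ matrix, so $P$ is a linear combination of $2\times2$ minors of $A$.

For a symmetric tensor $A$ the sum telescopes:
$$P(A)=\sum_{i=0}^{k-1}\big(|\operatorname{tr}^{i+1}A|^2-|\operatorname{tr}^iA|^2\big)=|\operatorname{tr}^kA|^2-|A|^2.\tag{10}$$

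## 5. The building block

Fix a smooth radial function $\chi$, nonincreasing in $|x|$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. We also write $\chi(r)$ for its profile. Let $\Gamma_k$ be the standard radial fundamental solution of $\Delta^k$. Put
$$\phi=(\chi,\nabla\chi),\qquad\psi_k=\Gamma_k*\chi,\qquad G_k=D^{2k}(\psi_k,\nabla\psi_k).$$
Then $G_k$ is a smooth gradient field with values in symmetric tensors, and $\operatorname{tr}^kG_k=\phi$. Since $D^{2k}\Gamma_k$ is homogeneous of degree $-n$ away from the origin,
$$|D^jG_k(x)|\le C_{j,k}(1+|x|)^{-n-j}.\tag{11}$$

**Lemma 8.** The field $G_k$ is constant on $B_1$. For each $t\in(0,n/2)$,
$$\varepsilon_k:=\sup_x|x|^t|DG_k(x)|\longrightarrow0\qquad\text{as }k\to\infty.$$

*Proof.* On $B_1$ we have $\Delta^k\psi_k=1$. So $\psi_k$ is analytic there, and its Taylor series at $0$ is a series in $|x|^2$. For $j\ge k$, $\Delta^k|x|^{2j}$ is a nonzero multiple of $|x|^{2j-2k}$. Hence the terms with $j>k$ vanish. Thus $\psi_k$ is a polynomial of degree $2k$ on $B_1$, and $G_k$ is constant there.

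Let $H=DG_k$. Since $H\in L^2$ and $\Delta^kH=D^{2k}D\phi$, up to the order of indices we have
$$\widehat H(\xi)=\widehat{D\phi}(\xi)\otimes(\xi/|\xi|)^{\otimes2k}.$$
By Fourier inversion and dominated convergence,
$$\sup|H|^2\le C\iint|\widehat{D\phi}(\xi)|\,|\widehat{D\phi}(\eta)|\Big(\frac{\xi\cdot\eta}{|\xi||\eta|}\Big)^{2k}d\xi\,d\eta\longrightarrow0.$$

The multiplier has norm one and is homogeneous of degree zero. Therefore
$$\|H\|_2=\|D\phi\|_2,\qquad\|x\cdot\nabla H\|_2=\|x\cdot\nabla D\phi\|_2.$$
The function $|H|^2=|D^{2k+1}\psi_k|^2+|D^{2k+2}\psi_k|^2$ is radial. Along each ray,
$$r^n|H|^2(r)\le2\int_r^\infty|H|\,|\rho\,\partial_\rho H|\,\rho^{n-1}d\rho.$$
Averaging over rays gives $|x|^n|H(x)|^2\le C\|H\|_2\|x\cdot\nabla H\|_2\le C$, uniformly in $k$. Hence $\varepsilon_k\le C(\sup|H|)^{1-2t/n}\to0$. ∎

**Proposition 9.** Let $0<\gamma<\frac n2-1$ and $\lambda>1$, and put $\mu(r)=\min\{r^\lambda,r^{-\gamma}\}$. For large $k$ there is $w\in C^1(\mathbb R^n,\mathbb R^N)$, smooth off the origin and with $w(0)=0$, such that $G=Dw$ has the following properties.

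1. $T:=G(0)\ne0$, and
$$|DG(x)|\le C\frac{\mu(|x|)}{|x|},\qquad|G(x)-T|\le C|x|^\lambda,\qquad|G(x)|\le C|x|^{-\gamma}.$$
2. The set $K=\{jT+G(x):j\in\mathbb Z,\ x\in\mathbb R^n\}$ is $P$-positive. It contains $\mathbb ZT$.

*Proof.* Fix $t\in(1+\gamma,n/2)$ and define
$$G(x)=\int_0^\infty\mu(\tau)\,G_k(x/\tau)\,\frac{d\tau}\tau .$$
This field is continuous, tends to $0$ at infinity, and is smooth off the origin by (11). It is a superposition of gradients, so it is a gradient. In the rest of this proof, constants do not depend on $k$.

Let $r=|x|$. By Lemma 8, only $\tau\le r$ contributes to $DG(x)$. For those $\tau$ we have $\mu(\tau)\le\mu(r)(r/\tau)^\gamma$. Hence
$$|DG(x)|\le\varepsilon_k\,\mu(r)\,r^{\gamma-t}\int_0^r\tau^{t-\gamma-2}d\tau=C\varepsilon_k\frac{\mu(r)}r.\tag{12}$$
Integrating along rays gives the other two estimates in item 1.

For $|\theta|=1$ we have $\operatorname{tr}^kG(r\theta)=(E_0(r),-E_1(r)\theta)$, where
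$$E_0(r)=\int_0^\infty\mu(\tau)\chi(r/\tau)\frac{d\tau}\tau,\qquad E_1(r)=\int_0^\infty\mu(\tau)|\chi'(r/\tau)|\frac{d\tau}\tau.$$
These functions do not depend on $k$. Since $E_0(0)>0$, we have $T\neq0$. Since $\chi'$ is supported in $[1,2]$,
$$-rE_0'(r)\ge E_1(r)\ge c\,\mu(r).$$

Set $G(\infty)=0$ and $E_0(\infty)=0$. Integrating (12) along a ray gives
$$|G(r\theta)-G(r'\theta)|\le C\varepsilon_k\big(E_0(r)-E_0(r')\big),\qquad0\le r\le r'\le\infty.\tag{13}$$
Integrating along a great circle gives, for finite $r,r'$,
$$|G(r'\theta)-G(r'\theta')|\le C\varepsilon_kE_1(r')|\theta-\theta'|\le2C\varepsilon_k|E_1(r)\theta-E_1(r')\theta'|.$$
Together these prove
$$|A'-A|\le C\varepsilon_k\,|\operatorname{tr}^k(A'-A)|\tag{14}$$
for $A=jT+G(x)$ and $A'=j'T+G(y)$ with $j=j'$.

If $j<j'$, write
$$A'-A=\big(G(0)-G(x)\big)+(j'-j-1)\big(G(0)-G(\infty)\big)+\big(G(y)-G(\infty)\big).$$
By (13), the norm of each summand is at most $C\varepsilon_k$ times the first component of its $\operatorname{tr}^k$, which is nonnegative. Adding proves (14) in this case too.

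Fix $k$ with $C\varepsilon_k\le\frac12$. Then (10) gives $P(A'-A)\ge3|A'-A|^2$ on $K$. ∎

## 6. The examples

Let $0<\alpha\le1$ and $0<d<d_\alpha$. The case $\alpha=1$ will give Theorem 2. Choose $\gamma\in(0,\frac n2-1)$ and $\lambda>1$ such that
$$d=\frac n\sigma,\qquad\sigma=\Big(1+\frac\alpha\gamma\Big)\frac{\lambda}{\lambda-\alpha}.$$
This is possible by continuity: $n/\sigma\to0$ as $\gamma\to0$, and $n/\sigma\to d_\alpha$ as $\gamma\to\frac n2-1$ and $\lambda\to\infty$. Fix $P,w,G,T,K$ from Proposition 9.

### 6.1 Truncating the block

For small $r$, put $\rho=r^{1+\alpha/\gamma}$ and $s=r^\sigma$. Then $4s<\rho<r/4$, and
$$(\rho/r)^\gamma=r^\alpha,\qquad(s/\rho)^\lambda=s^\alpha.$$
Let $W(x)=\rho\,w(x/\rho)$, and define
$$v_r(x)=\chi(2x/r)\Big[W(x)-\chi(x/s)\big(W(x)-Tx\big)-W(re_1)\Big].$$
This map is smooth and supported in $\overline B_r$. Its gradient equals $T$ on $\overline B_s$ and $G(x/\rho)$ on $\{2s\le|x|\le r/2\}$.

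The two remaining regions are the *shells* $\{R<|x|<2R\}$ with $R=s$ and $R=r/2$. By Proposition 9, the derivatives of order $j=0,1,2$ of $W-Tx$ on the inner shell, and of $W-W(re_1)$ on the outer shell, are bounded by $CR^{1+\alpha-j}$. So, with $C$ independent of $r$,
$$|Dv_r|\le C\ \text{ everywhere},\qquad|D^2v_r|\le CR^{\alpha-1}\ \text{ on each shell}.\tag{15}$$

### 6.2 The Cantor set

The *core* of generation $0$ is $\overline B_{1/2}$, and $s_0=\frac12$. Suppose the cores of generation $j-1$ are closed balls of radius $s_{j-1}$. Choose $r_j$ small. In the interior of each of these cores, place the same number
$$N_j\ge c_n(s_{j-1}/r_j)^n$$
of disjoint closed balls of radius $r_j$. Let $\mathcal Z_j$ be the set of all their centres. The cores of generation $j$ are the balls $\overline B_{s_j}(z)$, $z\in\mathcal Z_j$, where $s_j=r_j^\sigma$.

Put $p_j=(N_1\cdots N_j)^{-1}$. We have $p_j\le C_jr_j^n$ with $C_j$ independent of $r_j$, so we may take $r_j$ so small that $p_j\le r_j^{\,n-1/j}$. Let $\Sigma$ be the set of points that lie in a core of every generation.

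**Lemma 10.** The Cantor set $\Sigma$ has Hausdorff dimension $d$ and upper Minkowski dimension $n$.

*Proof.* There are at most $r_j^{-n}=s_j^{-d}$ cores of generation $j$, so $\dim\Sigma\le d$.

Consider the probability measure on $\Sigma$ that gives mass $p_j$ to each core of generation $j$. Fix $d'<d$. Then $p_j\le s_j^{d'}$ for large $j$. Take a small ball of radius $R\in[s_j,s_{j-1})$.

- If $R\le r_j$, its mass is at most $Cp_j\le CR^{d'}$.
- If $R>r_j$, its mass is at most $C(R/r_j)^np_j\le C(R/s_{j-1})^np_{j-1}\le CR^{d'}$.

The mass distribution principle gives $\dim\Sigma\ge d'$.

Finally, $\Sigma$ contains $1/p_j\ge r_j^{-n+1/j}$ points that are $r_j$-separated. This gives the Minkowski dimension. ∎

### 6.3 The map

Define
$$u(x)=\sum_{j\ge1}\sum_{z\in\mathcal Z_j}v_{r_j}(x-z).$$
The $j$-th inner sum has gradient bounded by $C$. It is supported in the cores of generation $j-1$, whose total volume is at most $C2^{-j}$. So the series converges in $W^{1,2}_0(B_1)$. It is locally finite off $\Sigma$, so $u$ is smooth on $\mathbb R^n\setminus\Sigma$.

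Let $x\notin\Sigma$. Let $j$ be the last generation with a core containing $x$, or $j=0$ if there is none. Then $Du(x)$ equals $jT$, or equals $jT+Dv_{r_{j+1}}(x-z)$ for one $z\in\mathcal Z_{j+1}$. This has two consequences.

- We have $|Du(x)|\ge j|T|-C$. Hence $|Du(x)|\to\infty$ as $x\to\Sigma$, and $\operatorname{Sing}u=\Sigma$.
- We have $Du(x)\in K$ unless $x$ lies in one of the translated shells. These open shells are pairwise disjoint.

By Lemma 7, there is an elliptic $F_0$ with $DF_0=DP$ on $K$. Define
$$f_0=(DF_0-DP)(Du)\ \text{ off }\Sigma,\qquad f_0=0\ \text{ on }\Sigma.$$

**Lemma 11.** We have $f_0\in C^{0,\alpha}(\mathbb R^n)$. In particular, $f_0$ is Lipschitz when $\alpha=1$.

*Proof.* The field $f_0$ vanishes outside the shells and on their boundaries. Restrict it to one shell of inner radius $R$ and extend by zero. Since $DF_0-DP$ is Lipschitz, (15) shows that this piece has Lipschitz constant at most $CR^{\alpha-1}$. It is therefore bounded by $CR^\alpha$, and its $C^{0,\alpha}$ norm is bounded independently of the shell. For any $x,y$, at most two pieces contribute to $f_0(x)-f_0(y)$. ∎

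### Proof of Theorem 1(b)

Let $\alpha<1$. Take $F=F_0^\sharp=F_0+\sum g_i$ as in (9), and put
$$f=(DF-DP)(Du)=f_0+\sum_iDg_i(Du).$$

Fix $i$. Since $|Du|\to\infty$ at $\Sigma$, the set where $Du\in\operatorname{spt}\zeta_i$ stays away from $\Sigma$, and $D^2u$ is bounded on it. As $\epsilon_i\to0$, the field $Dg_i$ tends to zero uniformly while its Lipschitz constant stays bounded. The same is then true of $Dg_i(Du)$, extended by zero on $\Sigma$. Since $\alpha<1$, we can choose $\epsilon_i$ so small that $\|Dg_i(Du)\|_{C^{0,\alpha}}\le2^{-i}$.

Thus $F$ is smooth and elliptic, $f\in C^{0,\alpha}$, and
$$\operatorname{div}\big(DF(Du)-f\big)=\operatorname{div}DP(Du)=0.$$
By convexity, $u$ is the unique minimizer with zero boundary values. Its singular set is $\Sigma$, which has dimension $d$. ∎

### Proof of Theorem 2

Let $\alpha=1$. For $x,y\notin\Sigma$ put $Z=Du(x)-Du(y)$. By ellipticity of $F_0$, Lemma 11 and Young's inequality,
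$$
\begin{aligned}
2P(Z)&=\big(DF_0(Du(x))-DF_0(Du(y))\big)\cdot Z-\big(f_0(x)-f_0(y)\big)\cdot Z\\
&\ge c|Z|^2-C|x-y|^2.
\end{aligned}\tag{16}
$$

We compensate for the last term with extra components whose gradient records the position. Let $V:\mathbb R^n\to\mathbb R^{n^2}$ consist of the $n$ vector fields $V_a(x)=x_a\,x$. Then $DV_a=x_aI+x\otimes e_a$, so $x\mapsto DV(x)$ is linear and injective. Moreover,
$$\pi(DV_a)=(n+1)^2x_a^2-(n+3)x_a^2.$$
Let $P'$ be the sum of $\pi$ over these $n$ blocks. Then
$$P'\big(DV(x)-DV(y)\big)=(n^2+n-2)|x-y|^2.$$

Put $U=(u,V)$ and $\widetilde P(A,A')=P(A)+\Lambda P'(A')$. By (16), for large $\Lambda$ the set
$$\widetilde K=\{DU(x):x\in\mathbb R^n\setminus\Sigma\}$$
is $\widetilde P$-positive. It is a smooth graph over an open subset of the linear space $DV(\mathbb R^n)$, so it is an embedded submanifold. It is a closed set because $|Du|\to\infty$ at $\Sigma$.

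Lemma 7 gives a smooth elliptic $F$ with $DF=D\widetilde P$ on $\widetilde K$. Since $\Sigma$ is a null set,
$$\operatorname{div}DF(DU)=\operatorname{div}D\widetilde P(DU)=0.$$
So $U\in W^{1,2}(B_1)$ is the unique minimizer of $\int_{B_1}F(DU)$ for its boundary values. Its singular set is $\Sigma$, and Lemma 10 completes the proof. ∎
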